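\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Coro}[Theorem]{Corollary}
\newtheorem{assumpt}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{A converse of the Lagrange--Dirichlet theorem for bound-states of Hamiltonian Schr\"odinger systems}
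\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real bound-states of semilinear Schr\"odinger systems with an analytic Hamiltonian. Under a positivity condition, satisfied by the positive solutions of the usual models, we prove that a bound-state is orbitally stable \textit{if and only if} it is a strict local minimizer of the energy at fixed masses. The real part of the linearized operator may have any kernel and any Morse index, and the orbit need not be periodic. The main tool is an expanding vector field attached to an arbitrary analytic function, which also yields Palamodov's total instability statement in classical mechanics. For nonlinearities of class $C^2$, we extend the mass-transfer criterion of Correia, Oliveira and Silva to non-closed orbits.

\vskip10pt
\noindent\textbf{Keywords}: Schr\"odinger systems; bound-states; orbital stability; Lagrange--Dirichlet theorem.
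\vskip10pt
\noindent\textbf{AMS Subject Classification 2020}: 35Q55, 35B35, 37K45, 70H14.
\end{abstract}

\section{Introduction}

This paper deals with semilinear Schr\"odinger systems of the form
\begin{equation}\label{sys}
\uu_t=JH'(\uu),\qquad J=\mathrm{diag}\Big(\frac1{i\lambda_j}\Big),\qquad H(\uu)=\frac12\int|\nabla\uu|^2+\int F(\uu),
\end{equation}
posed in $X=H^1(\R^d;\C^m)$. We take $\lambda_j>0$, as can always be arranged by conjugating some components. For $\xi\in\R^m$, the products $\xi\uu$ and $e^{i\xi}\uu$ are taken componentwise. To a gauge invariance $F(e^{it\xi}\,\cdot)=F$ and to the translations correspond the mass and the momentum
$$
M_\xi(\uu)=\frac12\sum_j\lambda_j\xi_j\int|u_j|^2,\qquad P(\uu)=\frac12\sum_j\lambda_j\,\mathrm{Im}\int\bar u_j\nabla u_j .
$$
We fix one gauge invariance $\omega$, with $\omega_j>0$. A \textit{bound-state} is a critical point $\QQ\ne0$ of the action $S=H+M_\omega$, so that $e^{it\omega}\QQ$ solves \eqref{sys}.

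Let $\TT$ be a compact connected group of gauge invariances containing $\{e^{it\omega}\}_{t\in\R}$, and set
$$
\OO=\{e^{i\xi}\QQ(\cdot+y):\ e^{i\xi}\in\TT,\ y\in\R^d\}.
$$
The bound-state is \textit{orbitally stable} if, for every $\eps>0$, the solutions starting close enough to $\QQ$ stay within distance $\eps$ of $\OO$ for all $t\ge0$. The smallest choice for $\TT$ is the closure of $\{e^{it\omega}\}$. It gives the usual notion of stability, whether or not $e^{it\omega}\QQ$ is periodic. In the Lie algebra of $\TT$ we fix a complement $\fg\ni\omega$ of $\{\xi:\xi\QQ=0\}$, and we call $M_\xi$, $\xi\in\fg$, \textit{the masses}. We say that $\QQ$ is a \textit{local minimizer} if $H(\uu)\ge H(\QQ)$ for all $\uu$ near $\QQ$ with the same masses, and a \textit{strict} one if equality forces $\uu\in\OO$.

The stability of strict minimizers is the analogue of the Lagrange--Dirichlet theorem. Its converse is known under additional hypotheses, of two kinds. The first kind asks for a negative second variation. Following Shatah and Strauss \cite{SS} and Gon\c calves Ribeiro \cite{GR}, Correia, Oliveira and Silva \cite{COS} consider \textit{minimal} bound-states, that is, local minima of $S$ on some $C^1$ hypersurface. They compute the Hessian $A$ of $H$ along an $m$-parameter family of dilations and mass transfers. Their main theorem states that a real minimal bound-state with closed orbit and $x\cdot\nabla\QQ\in X$ is unstable if $A$ has a negative eigenvalue. They leave open the case of non-closed orbits. The recent zero-frequency theory of Fukaya and Hayashi \cite{FH} also rests on a negative direction.

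The second kind concerns the kernel of $S''(\QQ)$. Grillakis, Shatah and Strauss \cite{GSS} require it to be generated by the symmetries. So do Comech and Pelinovsky \cite{CP} and Maeda \cite{Ma}, who treat critical points of the mass along a branch of Morse index one. An additional kernel direction has been handled when a particular higher-order coefficient does not vanish \cite{Oh,KO}.

With an arbitrary kernel, one meets Lyapunov's problem of inverting the Lagrange--Dirichlet theorem. The converse is false for smooth potentials. For analytic potentials in finite dimension it was proved only very recently: by Yuan \cite{Yu} at critical points which are not minima, for the Euclidean metric, and by Beretti, Jentzen and Kuckuck \cite{BJK} in general. These theorems do not apply to \eqref{sys}, where the degenerate modes exchange energy with infinitely many others. Our goal is to prove the converse for \eqref{sys}.

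We now list the assumptions. The first one is in force throughout.

\begin{assumpt}[Local well-posedness]\label{a1}
$F\in C^2(\C^m;\R)$, $F(0)=0$, $F'(0)=0$ and $|F''(z)|\le C(1+|z|^{p-2})$ for some $p>2$ with $(d-2)p\le2d$. Each $\uu_0\in X$ generates a unique solution $\uu\in C([0,T],X)$, with $T=T(\|\uu_0\|_X)$, which conserves the energy, the masses and the momentum.
\end{assumpt}

\begin{assumpt}[Analyticity]\label{a2}
$F(\bar z)=F(z)$, and $H$ is real analytic on a neighborhood of $\QQ$ in $X$.
\end{assumpt}

Analyticity is automatic if $F$ is a polynomial in $z,\bar z$. For real $\QQ$, the form $S''(\QQ)$ splits into a form $L_+$ on real parts and a form $L_-$ on imaginary parts.

\begin{assumpt}[Positivity]\label{a3}
$\QQ$ is real, $S''(0)$ is coercive on $X$, $L_-\ge0$ and $\ker L_-=\fg\QQ$.
\end{assumpt}

We call $\QQ$ \textit{totally unstable} if the solutions with the masses and momentum of $\QQ$ and with $H(\uu)<H(\QQ)$ have the following two properties. They exist with data arbitrarily close to $\QQ$; and, for some $\eps,C>0$, none of them stays within distance $\eps$ of $\OO$ for a time longer than $C/(H(\QQ)-H(\uu))$.

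\begin{Theorem}\label{main}
Under Assumptions \ref{a1}--\ref{a3}, the bound-state $\QQ$ is orbitally stable if and only if it is a strict local minimizer. If it is not a local minimizer, then it is totally unstable.
\end{Theorem}

\begin{remark}
Nothing is assumed about the kernel or the Morse index of $L_+$, and $\QQ$ need not be minimal, isolated, symmetric or part of a branch. Any continuous path leaving $\OO$ at $\QQ$, along which the masses are constant and $H\le H(\QQ)$, proves instability, however flat $H$ is along it.
\end{remark}

Theorem \ref{main} does not cover non-analytic nonlinearities, nor bound-states violating Assumption \ref{a3}. For these we only have the following sufficient condition.

\begin{Theorem}\label{second}
Under Assumption \ref{a1} alone, let $\QQ$ be a minimal bound-state, possibly complex. Suppose that $\langle S''(\QQ)\Psi,\Psi\rangle<0$ for some $\Psi\in X$ annihilated by the differentials at $\QQ$ of the masses and of the momentum. Then $\QQ$ is totally unstable.
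\end{Theorem}

\begin{remark}
Take the smallest $\TT$. If the orbit is closed, then $\fg=\R\omega$, and the momentum condition is void for real $\QQ$ and $\Psi$. Thus Theorem \ref{second} contains the criterion of \cite{COS}. If the orbit is not closed, $A$ must be restricted to the transfers which preserve all the masses. Proposition \ref{nonclosed} shows that this restriction is necessary.
\end{remark}

Assumption \ref{a3} can often be read off from the equation.

\begin{Prop}[Positive bound-states]\label{pos}
Let $F_0$ be a real polynomial, let $\alpha_k,\beta_k$ be multi-indices, and let
$$
F(z)=F_0(|z_1|^2,\dots,|z_m|^2)-\sum_kc_k\,\mathrm{Re}\,(z^{\alpha_k}\bar z^{\beta_k}),\qquad c_k>0 .
$$
Let $\TT$ be the torus with Lie algebra $\{\xi:(\alpha_k-\beta_k)\cdot\xi=0\ \forall k\}$. If $S''(0)$ is coercive, then every bound-state with positive components satisfies Assumptions \ref{a2} and \ref{a3}.
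\end{Prop}

This class contains the scalar equations with polynomial nonlinearity and the four models of \cite{COS}: second harmonic generation, three-wave interaction, third harmonic generation and Rabi coupling (after a change of sign of one component, if needed).

\begin{Coro}[$L^2$-critical instability]\label{crit}
If $F$ is the sum of a quadratic form and of a homogeneous function of degree $2+4/d$, then every bound-state satisfying Assumptions \ref{a2} and \ref{a3} is orbitally unstable.
\end{Coro}

The $L^2$-critical results of \cite{COS} require a detuning between the components or, for Rabi coupling, unequal masses. No such condition appears here.

\begin{example}[Cubic Schr\"odinger system]\label{ex}
Let $d=1$, $\lambda_1=\lambda_2=1$, $\nu>0$, $\kappa\ge1$ and
$$
F(z)=\frac{1-\nu}2|z_2|^2-\frac{|z_1|^4+2\kappa|z_1z_2|^2+|z_2|^4}{4(1+\kappa)} .
$$
Then $\QQ=(q,q)$, with $q=\sqrt2\,\mathrm{sech}\,x$, is a bound-state for $\omega=(1,\nu)$. Let $\TT$ be the closure of $\{e^{it\omega}\}$.
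\end{example}

\begin{Prop}\label{nonclosed}
In Example \ref{ex}, $\QQ$ is minimal, and the following holds.
\begin{enumerate}
\item If $\nu$ is irrational and $\frac{\kappa-1}{\kappa+1}<\big(\frac{\nu-1}{\nu+1}\big)^2$, then $A$ has a negative eigenvalue, but $\QQ$ is orbitally stable.
\item If $\nu=\kappa=1$, then $L_-\ge0$ and $\QQ$ is orbitally stable, but it is not a strict local minimizer. Hence the condition on $\ker L_-$ cannot be dropped from Theorem \ref{main}.
\end{enumerate}
\end{Prop}

Let us indicate where the ideas come from. For non-minimizers we use a virial function $p\cdot Y(z)$, in the tradition of Chetaev and Palamodov \cite{Pa1,Pa2}, and the use of resolution of singularities in this problem goes back to \cite{Pa1}. The new point is the construction of $Y$ (Theorem \ref{field}). We resolve singularities only for finite configurations of points, pass to the continuum with the finiteness principle of Fefferman and Shvartsman \cite{FS}, and then regularize each direction at its own scale. For non-strict minimizers, the plan of tracking a formal curve with quadratic support by means of a logarithmic vector field is modelled on \cite{BJK}. The correction of the curve by regularized minimum problems is taken from \cite{Yu}. We use no result of these two papers.

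\section{Reduction and first stability criteria}

We write $\|\cdot\|$ for the norm of $X$ and $(\uu,\mathbf v)=\mathrm{Re}\sum_j\lambda_j\int u_j\bar v_j$, also for the associated duality. Thus \eqref{sys} reads $(i\uu_t,\phi)=dH(\uu)\phi$ for all $\phi\in X$. It is standard that Assumption \ref{a1} implies $S\in C^2(X)$, $\QQ\in H^2$, and the compactness of the form $S''(\QQ)-S''(0)$.

\subsection{Removing the symmetries}

Let $T_\alpha$ run over $\partial_{x_1},\dots,\partial_{x_d}$ and the operators $i\xi$, for $\xi$ in a basis of $\fg$. Up to sign, the quantities $I_\alpha(\uu)=\frac12(iT_\alpha\uu,\uu)$ are the momenta and the masses. The vectors $\zeta_\alpha=T_\alpha\QQ$ lie in $\ker S''(\QQ)$. They are independent, because $i\xi\QQ+y\cdot\nabla\QQ=0$ makes $|\QQ|$ constant in the direction $y$. Since $I_\alpha$ is invariant under the whole group, $(i\zeta_\alpha,\zeta_\beta)=dI_\alpha(\QQ)\zeta_\beta=0$. Hence the elements of the slice $\{\mathbf v:(\mathbf v-\QQ,\zeta_\alpha)=0\ \forall\alpha\}$ are written uniquely as
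\begin{equation}\label{slice}
\mathbf v=\QQ+w+\sum_\alpha c_\alpha\,i\zeta_\alpha,\qquad w\in X_0:=\{w\in X:(w,\zeta_\alpha)=(w,i\zeta_\alpha)=0\ \forall\alpha\}.
\end{equation}
By the Implicit Function Theorem, the equations $I_\alpha(\mathbf v)=I_\alpha(\QQ)+\mu_\alpha$ determine $c=O(\|w\|^2+|\mu|)$ as an analytic function of small $(w,\mu)$. We denote the resulting point by $\mathbf v_\mu(w)$ and set
$$
\HH_\mu(w)=S(\mathbf v_\mu(w))-S(\QQ),\qquad\HH=\HH_0 .
$$
Then $d\HH(0)=0$, and $\HH''(0)$ is the restriction of $S''(\QQ)$ to $X_0$.

\begin{Lemma}\label{red}
As long as a solution stays close enough to $\OO$, it can be written as $\uu(t)=e^{\theta(t)\cdot T}\mathbf v_\mu(w(t))$, where $\mu$ is constant, $\|w\|+|\mu|$ is comparable to $\dist(\uu,\OO)$, and
\begin{equation}\label{ham}
(iw_t,\phi)=d\HH_\mu(w)\phi\qquad\text{for all }\phi\in X_0 .
\end{equation}
\end{Lemma}

\begin{proof}
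The group $\TT$ is compact and $\QQ(\cdot+y)\rightharpoonup0$ as $|y|\to\infty$. So every point of $\OO$ near $\QQ$ has the form $e^{\theta\cdot T}\QQ=\QQ+\theta\cdot\zeta+o(|\theta|)$ with $\theta$ small. If $\mathbf v$ is in the slice, pairing with the $\zeta_\alpha$ gives $|\theta|\le C\|\mathbf v-e^{\theta\cdot T}\QQ\|$. Hence $\|\mathbf v-\QQ\|\le C\dist(\mathbf v,\OO)$ for $\mathbf v$ in the slice and near $\QQ$.

Since $\uu\in C(H^1)\cap C^1(H^{-1})$, the functions $(\uu(t),e^{\theta\cdot T}\zeta_\alpha)$ are $C^1$ in $(t,\theta)$. The Implicit Function Theorem gives $\theta\in C^1$ such that $\mathbf v=e^{-\theta\cdot T}\uu$ lies in the slice, and the previous bound allows us to continue $\theta$ while $\uu$ is close to $\OO$. We have
$$
(i\mathbf v_t,\cdot)=dH(\mathbf v)-\sum_\alpha\dot\theta_\alpha\,dI_\alpha(\mathbf v).
$$
Apply this identity to $d\mathbf v_\mu(w)\phi$, which all the $dI_\alpha(\mathbf v)$ annihilate. The right-hand side becomes $d\HH_\mu(w)\phi$. By the orthogonality relations above, the left-hand side becomes $(iw_t,\phi)$.
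\end{proof}

\subsection{An unstable direction - Proof of Theorem \ref{second}}

In these coordinates, the argument of \cite{SS,GR,COS} is short. Subtracting from $\Psi$ a combination of the $\zeta_\alpha$, we obtain $\psi\in X_0$ with $\HH''(0)(\psi,\psi)<0$. So $\HH(\tau\psi)<0$ for small $\tau\neq0$, and near $0$ the function $\HH$ is concave in the direction $\psi$.

Let $\mathcal V$ be the hypersurface on which $\QQ$ minimizes $S$. Since $S''(\QQ)\ge0$ on $T_\QQ\mathcal V$, the vector $\psi$ is transverse to $\mathcal V$. For small $w$ there is therefore a small $\tau$, $|\tau|\le1$, with $\mathbf v_0(w+\tau\psi)\in\mathcal V$, and
$$
0\le\HH(w+\tau\psi)\le\HH(w)+\tau\,d\HH(w)\psi .
$$
Consider a solution with $\mu=0$ and $\HH<0$. While it is close to $\OO$, the continuous function $\frac d{dt}(iw,\psi)=d\HH(w)\psi$ has modulus at least $|\HH|$, and hence a constant sign. As $(iw,\psi)$ is bounded, this lasts for a time at most $C/|\HH|$.\hfill\qed

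\subsection{The reduced potential}\label{sec:pot}

From here to the end of Section \ref{sec:deg}, Assumptions \ref{a2} and \ref{a3} hold. Then $X_0=E\oplus iE$, where $E$ consists of the real functions orthogonal to $\fg\QQ$ and to the $\partial_{x_k}\QQ$. We write $w=a+ib$ and $V(a)=\HH(a,0)$. Conjugation preserves the slice, the masses and the condition $P=0$, so the analytic function $\HH(a,b)$ is even in $b$. Embedding $E$ in $E^*$ through $(\cdot,\cdot)$, equation \eqref{ham} with $\mu=0$ becomes
$$
a_t=\partial_b\HH,\qquad b_t=-\partial_a\HH\qquad\text{in }E^* .
$$

The forms $L_\pm$ are compact perturbations of coercive forms. In particular $L_-$ is coercive on $(\fg\QQ)^\perp$ and defines an isomorphism $K:E\to E^*$. We give $E^*$ the Hilbert norm $\|f\|_*^2=(f,K^{-1}f)$. Since $(a,a)\le C\|a\|\|a\|_*$, the form $L_++C\|\cdot\|_*^2$ is coercive on $E$ for large $C$. Hence $L_+$, with domain $E$, is the form of a self-adjoint operator in $E^*$. It is coercive on a subspace of finite codimension, so the essential spectrum of this operator is positive.

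Let $e_1,\dots,e_n$ be an $E^*$-orthonormal basis of eigenvectors for the nonpositive eigenvalues, and put
$$
\chi_j=K^{-1}e_j,\qquad z_j=(a,\chi_j),\qquad E_1=\{a\in E:z=0\}.
$$
Then $L_+$ is coercive on $E_1$, and $E_1$ is $L_+$-orthogonal to the $e_j$. The analytic Implicit Function Theorem gives
$$
\Phi(z)\in\sum_jz_je_j+E_1,\qquad dV(\Phi(z))|_{E_1}=0,\qquad\Phi(0)=0,\qquad\partial_j\Phi(0)=e_j .
$$
We write $a=\Phi(z)+\eta$, with $\eta\in E_1$, and define
$$
U(z)=V(\Phi(z)),\qquad\EE(z,\eta,b)=\HH(\Phi(z)+\eta,b)-U(z),\qquad p_j=(b,\partial_j\Phi(z)).
$$
The \textit{reduced potential} $U$ is analytic near $0\in\R^n$, with $U(0)=0$. For every small $z$, the function $\EE$ vanishes to second order at $(\eta,b)=0$, and its Hessian there is coercive. Thus
\begin{equation}\label{coer}
C^{-1}(\|\eta\|^2+\|b\|^2)\le\EE\le C(\|\eta\|^2+\|b\|^2),\qquad|\partial_z\EE|\le C\EE .
\end{equation}
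Along a solution with $\mu=0$,
\begin{equation}\label{exact}
\dot z_j=(\partial_b\HH,\chi_j),\qquad\dot p_j=-\partial_jU(z)-\partial_{z_j}\EE+\sum_k(b,\partial_j\partial_k\Phi(z))\,\dot z_k .
\end{equation}
Since $\partial_b\HH=Kb+O(\|w\|\|b\|)$ and $(Kb,\chi_j)=(b,e_j)$, we obtain
\begin{equation}\label{newton}
\dot z=p+O(\|w\|\EE^{1/2}),\qquad\dot p=-\nabla U(z)+O(\EE),\qquad|p|^2\le C\EE .
\end{equation}

\begin{Lemma}\label{stab}
$\QQ$ is a (strict) local minimizer if and only if $0$ is a (strict) local minimum of $U$. In the strict case, which includes $n=0$, $\QQ$ is orbitally stable.
\end{Lemma}

\begin{proof}
One implication follows by testing with $\mathbf v_0(\Phi(z))$. For the other, it suffices to consider points of the slice. By \eqref{slice} they have the form $\QQ+a+\xi\QQ+ib$, with $a\in E$, $\xi\in\fg$ and $b\perp\fg\QQ$. Solve the mass constraints for $\xi$. Then $S-S(\QQ)$ becomes an analytic function of $(a,b)$, even in $b$, equal to $V(a)$ for $b=0$, and with Hessian $L_-$ in $b$ at the origin. It is therefore at least $V(a)+c\|b\|^2\ge U(z)+c(\|\eta\|^2+\|b\|^2)$.

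If $0$ is a strict local minimum of $U$, then \eqref{coer} gives $\inf_{\|w\|=\rho}\HH>0$ for every small $\rho$. Moreover $\HH_\mu\to\HH$ uniformly near $0$ as $\mu\to0$. Since $\HH_\mu(w)$ is conserved, solutions starting close enough to $\QQ$ never reach $\|w\|=\rho$.
\end{proof}

\section{Weak instability in the degenerate cases}\label{sec:deg}

We denote by $B$ the closed unit ball of $\R^n$, and by $\Omega=2rB$, $r<1$, a small ball on a neighborhood of which $U$ is analytic. The following result will be used twice.

\begin{Theorem}[Fefferman--Shvartsman {\cite[Theorem 1.1]{FS}}]\label{FS}
To each point $x$ of a metric space, associate a nonempty compact convex set $\mathcal K(x)\subset\R^n$. Suppose that $\mathcal K$ has a $\lambda$-Lipschitz selection on every subset with at most $2^n$ points. Then it has a $C_n\lambda$-Lipschitz selection on the whole space, where $C_n\ge1$ depends only on $n$.
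\end{Theorem}

\subsection{Construction of an expanding vector field}

\begin{Theorem}\label{field}
Let $U$ be any real analytic function near $\Omega$ with $U(0)=0$. On $\{|z|<r,\ U(z)\ne0\}$ there are a bounded, locally Lipschitz vector field $Y$ and a symmetric matrix function $\mathsf L$ such that
$$
\nabla U\cdot Y=U\log\frac1{|U|}+O(|U|),\qquad0\le\mathsf L\le\log\frac1{|U|}+C,
$$
and $\frac d{dt}Y(z(t))=\mathsf L(z)\dot z+O(|\dot z|)$ almost everywhere along every $C^1$ curve. All the constants are uniform.
\end{Theorem}

We first need to approximate convex bodies by ellipsoids in a Lipschitz way.

\begin{Lemma}\label{ell}
To each compact convex set $\sigma=-\sigma\subset\R^n$ with nonempty interior one can associate a positive definite matrix $R(\sigma)$, Lipschitz in $\sigma$ for the Hausdorff distance, such that $R(\sigma)B\subset\sigma\subset CR(\sigma)B$. The constants depend only on $n$.
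\end{Lemma}

\begin{proof}
Let $h_\sigma$ be the support function, $\varphi$ the standard Gaussian density, and $\mathcal G(\sigma)=\int h_\sigma\nabla^2\varphi$. This matrix is nonnegative by convexity of $h_\sigma$, and it is Lipschitz and homogeneous of degree one in $\sigma$. For $|e|=1$,
$$
\mathcal G(\sigma)e=\int\nabla h_\sigma(x)\,(x\cdot e)\,\varphi(x)\,dx\in\sigma,
$$
because $\nabla h_\sigma\in\sigma$ almost everywhere. If $\mathcal G(\sigma)e\cdot e=0$, then the measure $\partial_e^2h_\sigma$ vanishes, and so $h_\sigma(e)=0$. These facts also hold when $\sigma$ has empty interior. By scaling and by compactness in the Hausdorff distance, there is $c>0$ such that
\begin{equation}\label{gauss}
\sigma\subset\rho B,\quad h_\sigma(e)\ge\rho/\sqrt n\qquad\Longrightarrow\qquad\mathcal G(\sigma)e\cdot e\ge c\rho .
\end{equation}
Let $\rho_i(\sigma)$ be the minimum of $\max_{x\in\sigma}\dist(x,\mathsf V)$ over the subspaces $\mathsf V$ of dimension $i-1$, and set
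$$
R(\sigma)=\frac1n\sum_{i=1}^n\mathcal G\big(\sigma\cap\rho_i(\sigma)B\big).
$$
Then $R(\sigma)B\subset\sigma$. The map $R$ is Lipschitz, because $\rho_i$ is, and because $\sigma\cap\rho B$ is the image of $\sigma$ under the nearest point projection onto $\rho B$.

By John's theorem, $R_0B\subset\sigma\subset\sqrt nR_0B$ for a positive matrix $R_0$, with eigenvalues $a_1\ge\dots\ge a_n$. Hence $a_i\le\rho_i\le\sqrt na_i$. If $e$ is a unit vector in the span of the first $i$ eigenvectors, then $a_ie\in\sigma\cap\rho_iB$. By \eqref{gauss}, the $i$-th largest eigenvalue of $R$ is at least $ca_i/n$. So $R_0^{-1}R$ is bounded and its determinant is bounded below. Its inverse is then bounded, which gives $\sigma\subset CRB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
For a number or a vector $x$, put $G(x)=x\log(1/|x|)$, with $G(0)=0$. A map $v$ from a subset of $\Omega$ to $\R^n$ will be called \textit{admissible} if, at all points of its domain,
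\begin{equation}\label{adm}
\begin{gathered}
|v(x)-v(y)-G(x-y)|\le C_*|x-y|,\qquad|v(x)-G(x)|\le C_*|x|,\\
|\nabla U(x)\cdot v(x)-G(U(x))|\le C_*|U(x)| .
\end{gathered}
\end{equation}
Set $j_1=2^n$, $j_2=(n+1)j_1+1$ and $k=(n+1)j_2+1$.

\medskip\noindent\textit{Step 1: for a suitable $C_*$, every set with at most $k$ points carries an admissible map.}
Consider the following analytic functions of $(x_1,\dots,x_k)$, near $\Omega^k$: the coordinates of the $x_i$, those of the $x_i-x_j$, and the $U(x_i)$. Apply resolution of singularities \cite[Corollary 4.9]{BM} to the product of those which are not identically zero. We obtain a proper surjective analytic map $\pi$, from an analytic manifold onto a neighborhood of $\Omega^k$, such that each of these functions $f$ has the form $f\circ\pi=u(y)y^\alpha$ in local coordinates, with $u$ nowhere zero. Finitely many compact pieces of charts cover $\pi^{-1}(\Omega^k)$.

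Given a configuration, choose a preimage $y$ in one of these pieces, and let $(v_1,\dots,v_k)$ be the image under $d\pi$ of $\Upsilon=\sum_lG(y_l)\partial_{y_l}$. If $f\ne0$ at the configuration, then
$$
df(v_1,\dots,v_k)=f\,\Big(\sum_l\alpha_l\log\frac1{|y_l|}+\frac{\Upsilon u}u\Big)=G(f)+O(|f|).
$$
If $f=0$, the left-hand side vanishes. Finally, applying $G$ to each coordinate of a vector $x$ gives $G(x)+O(|x|)$, since $|x^l|\log(|x|/|x^l|)\le|x|$. Thus $x_i\mapsto v_i$ satisfies \eqref{adm}.

\medskip\noindent\textit{Step 2: a field defined modulo convex bodies.}
Let $\mathcal W$ be the set of $1$-Lipschitz maps $W:\Omega\to\R^n$ with $|W(x)|\le|x|$ and $|\nabla U\cdot W|\le|U|$. Put $\sigma(z)=\{W(z):W\in\mathcal W\}$. These sets are compact, convex and symmetric, and they are $1$-Lipschitz in $z$. The fields $cU(\cdot)e$, $|e|\le1$, belong to $\mathcal W$ for small $c$, so
\begin{equation}\label{size}
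c|U(z)|B\subset\sigma(z)\subset|z|B .
\end{equation}

Let $\Gamma_j(z)$ be the intersection, over all $\mathcal F\subset\Omega$ with at most $j$ points, of the compact convex sets $\{v(z):v\text{ admissible on }\mathcal F\cup\{z\}\}$. By Step 1 and Helly's theorem, $\Gamma_{j_2}(z)\ne\emptyset$. The graph of $\Gamma_{j_2}$ is compact, so the lexicographic minimum $Y^*(z)$ of $\Gamma_{j_2}(z)$ is a bounded Borel function. We claim that
\begin{equation}\label{core}
Y^*(y)-Y^*(z)-G(y-z)\in C\sigma(z)+C|y-z|B\qquad(y,z\in\Omega).
\end{equation}

For $\#\mathcal F\le j_1$, consider the set of values $v(z)$ of the admissible maps on $\mathcal F\cup\{y,z\}$ with $v(y)=Y^*(y)$. Any $n+1$ of these compact convex sets meet, because $Y^*(y)\in\Gamma_{j_2}(y)$. By Helly's theorem they have a common point $v_0$. It satisfies $v_0\in\Gamma_{j_1}(z)$ and $|Y^*(y)-v_0-G(y-z)|\le C_*|y-z|$.

Now apply Theorem \ref{FS} on $\Omega$, with
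$$
\mathcal K(z)=\Big\{\frac{v_0-Y^*(z)}{2C_*}\Big\},\qquad\mathcal K(x)=\{v:|v|\le|x|,\ |\nabla U(x)\cdot v|\le|U(x)|\}\quad(x\ne z).
$$
Both $v_0$ and $Y^*(z)$ lie in $\Gamma_{j_1}(z)$. Hence, on any $2^n$ points, the difference of two admissible maps, divided by $2C_*$, provides a $1$-Lipschitz selection. The global selection, divided by $C_n$, belongs to $\mathcal W$. So $v_0-Y^*(z)\in2C_*C_n\sigma(z)$, which proves \eqref{core}.

\medskip\noindent\textit{Step 3: regularization.}
For $|z|<r$ and $U(z)\ne0$, let $R=R(\sigma(z))$. This matrix is Lipschitz in $z$, and by \eqref{size} its eigenvalues satisfy $c|U(z)|\le\rho_j\le|z|$. Thus $\mathsf L=-\log R$ has the stated bounds.

Let $Y_s$ be the convolution of $Y^*$ with $s^{-n}\phi(\cdot/s)$, where $\phi$ is a smooth radial probability density supported in $B$. For $|x|\le1$ and $0<s\le r$, \eqref{core} gives
$$
Y^*(z+sx)=Y^*(z)+sx\log(1/s)+(R+s)O(1).
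$$
Here $R$ is evaluated at $z$, and $O(1)$ is a bounded vector or matrix. Integrating against $\phi$ and $\nabla\phi$,
\begin{equation}\label{moll}
Y_s(z)=Y^*(z)+(R+s)O(1),\qquad dY_s(z)=\log(1/s)\,\mathrm{Id}+(R/s+1)O(1).
\end{equation}
Take $0\le\psi\in C_c^\infty(1,2)$ with $\int\psi(s)\,ds/s=1$, and define
$$
Y(z)=\int_0^\infty\psi(R/s)\,Y_s(z)\,\frac{ds}s .
$$
This field is locally Lipschitz, and $\int\psi(R/s)\,ds/s=\mathrm{Id}$. Only the set $\bigcup_j(\rho_j/2,\rho_j)$ contributes, and its $ds/s$-measure is at most $n\log2$.

Since $\psi(R/s)(R+s)=R\,O(1)$, we get $Y(z)-Y^*(z)\in CRB\subset C\sigma(z)$. By \eqref{adm} and the definition of $\sigma$, the field $Y$ is bounded and $\nabla U\cdot Y=G(U)+O(|U|)$.

Along a $C^1$ curve, $R$ is differentiable almost everywhere, with $\dot R=O(|\dot z|)$, and
$$
\frac d{dt}Y=\int\psi(R/s)\,dY_s(z)\dot z\,\frac{ds}s+\int\Big[\frac d{dt}\psi(R/s)\Big]\big(Y_s(z)-Y^*(z)\big)\frac{ds}s .
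$$
We were free to subtract $Y^*(z)$ because the bracket has integral zero. By \eqref{moll}, the first term is $\mathsf L\dot z+O(|\dot z|)$. In an eigenbasis of $R$, the matrix $[\frac d{dt}\psi(R/s)](R+s)$ has entries
$$
\dot R_{jk}\,\frac{\psi(x)-\psi(y)}{x-y}\,(y+1),\qquad x=\rho_j/s,\quad y=\rho_k/s,
$$
where the quotient is $\psi'(x)$ if $x=y$. The factor multiplying $\dot R_{jk}$ is bounded, as one sees by treating $y\le4$ and $y>4$ separately. It vanishes unless $x$ or $y$ is in $(1,2)$. So the second term is $O(|\dot z|)$.
\end{proof}

\subsection{Non-minimizers - Proof of Theorem \ref{main}, first part}\label{sec:non}

Suppose that $\QQ$ is not a local minimizer. By Lemma \ref{stab}, there are arbitrarily small $z$ with $U(z)<0$. The data $\mathbf v_0(\Phi(z))$ have the masses and momentum of $\QQ$, and smaller energy.

Consider any solution with $\mu=0$ and $\HH<0$, while $\|w\|\le\rho$. Since $\HH=U+\EE$, we have $U\le\HH<0$ and $\EE\le|U|$. By \eqref{newton} and Theorem \ref{field}, for almost every $t$,
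\begin{align*}
\frac d{dt}\big(p\cdot Y(z)\big)&=-\nabla U\cdot Y+p\cdot\mathsf Lp+O(\EE)+O(\rho|\mathsf L|\EE)\\
&\ge|U|\Big((1-C\rho)\log\frac1{|U|}-C\Big).
\end{align*}
If $\rho$ is small, the right-hand side is at least $|U|\ge|\HH|$. As $p\cdot Y$ is bounded, the solution leaves $\{\|w\|\le\rho\}$ within a time $C/|\HH|$. By Lemma \ref{red}, $\QQ$ is totally unstable.\hfill\qed

\subsection{Construction of a curve of minima}

It remains to treat non-strict minimizers. We may now assume that $U\ge0$ on $\Omega$ and that $0$ is not isolated in $Z=\{z\in\Omega:U(z)=0\}$. No solution of lower energy is available, so we shall make a solution drift along $Z$. Set
$$
K_z=\partial_b^2\HH(\Phi(z),0),\qquad g_z(y,y)=\big(d\Phi(z)y,\,K_z^{-1}d\Phi(z)y\big).
$$
After shrinking $\Omega$, this is an analytic Riemannian metric near $\Omega$, with $g_0=\mathrm{Id}$. Write $\mathsf C_z(y)=(\partial_yg_z)y-\frac12\nabla_zg_z(y,y)$, where $\partial_y$ is the derivative in $z$ in the direction $y$. For a curve $\gamma(t)$, with $D=t\frac d{dt}$, the rescaled covariant acceleration is
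$$
\Ac[\gamma]=t^2\big(g_\gamma\gamma''+\mathsf C_\gamma(\gamma')\big)=g_\gamma(D^2-D)\gamma+\mathsf C_\gamma(D\gamma).
$$

We first take $t$ to be a formal variable. Let $\LL$ be the field of real series $\sum_{\nu\in\mathbb Q}a_\nu t^\nu$ with finitely many terms below any given exponent, ordered so that $t$ is a positive infinitesimal. Let $\ord$ denote the least exponent. The field $\LL$ is complete for this valuation. In $\LL$, the notation $x=O(y)$ means $|x|\le C|y|$ for some real $C$. Thus $Dx=O(x)$ for every $x$, with a constant depending on $x$. Analytic functions extend to $\LL$ by Taylor expansion, and $D$ obeys the chain rule. We use three known facts.

\begin{itemize}
\item \textit{Transfer} \cite{DMM}. The field $\LL$ is an elementary extension of the o-minimal structure $\R_{\rm an}$, the real field with restricted analytic functions. So first-order properties of bounded subanalytic sets hold for their points over $\LL$. A first-order property of the element $t\in\LL$ holds for all small real $t>0$.
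\item \textit{Overspill} \cite{CLR}. The field $\LL$ remains o-minimal when one adds the functions $x\mapsto\sum_\nu f_\nu(x)t^\nu$ on $[-1,1]$, where $\nu\to\infty$ and the $f_\nu$ are real power series with radius of convergence greater than $2$. Consequently, if a first-order property of $C$, involving these functions, holds for all infinitely large $C\in\LL$, then it holds for some real $C$.
\item \textit{Regular cells} \cite{KP}. A compact subanalytic set is a finite union of subanalytic cells $\Sigma$. Each is a point or, in suitable orthogonal coordinates, the graph of a Lipschitz $C^2$ map $\phi$ over a bounded open set $O$, with $|\phi''|\le C/\dist(\cdot,\partial O)$. In the latter case, writing $\partial\Sigma=\overline\Sigma\setminus\Sigma$, Taylor's formula gives
\begin{equation}\label{flat}
\dist(y-x,T_x\Sigma)\le C\,\frac{|y-x|^2}{\dist(x,\partial\Sigma)}\qquad(x,y\in\Sigma).
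\end{equation}
\end{itemize}

\begin{Lemma}\label{formal}
There are $\hat\gamma\in Z(\LL)$, with $|\hat\gamma|=t+o(t)$, and a real $\Lambda$ such that $\hat\ell=\Ac[\hat\gamma]$ satisfies
$$
\hat\ell\cdot(y-\hat\gamma)+\Lambda|y-\hat\gamma|^2\ge0\qquad\text{for all }y\in Z(\LL).
$$
\end{Lemma}

\begin{proof}
If $\ord\gamma\ge1$ and $\ord h\ge1$, then
\begin{equation}\label{lin}
\Ac[\gamma+h]-\Ac[\gamma]=(D^2-D)h+O(t|h|).
\end{equation}
Put $c(\delta)=\delta(\delta-1)$, which is increasing for $\delta\ge1$, and define the compact subanalytic sets
$$
\mathcal N_\delta=\Big\{(z,\ell)\in Z\times B:\ \ell\cdot(y-z)+\frac{c(\delta)}2|y-z|^2\ge0\ \ \forall y\in Z\Big\}.
$$
A \textit{state of level} $\delta\in[1,\infty)$ is a point $x=(\gamma,\ell)\in\mathcal N_\delta(\LL)$ with $|\gamma|=t+o(t)$ and $\ord(\Ac[\gamma]-\ell)>\delta$. By curve selection, $Z$ contains a Puiseux arc with $|\gamma|=t$. With $\ell=0$, it gives a state of level $1$.

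Say that $(x',\delta')$ is \textit{later} than $(x,\delta)$ if $\delta'>\delta$ and $\ord(\gamma'-\gamma)>\delta$. In that case $\ord(x'-x)>\delta$, by \eqref{lin}. Take a maximal chain for this partial order, and let $L$ be the supremum of its levels. We show that $L=\infty$.

\medskip\noindent\textit{Step 1: if $L$ is finite and not attained, there is $\bar\gamma\in\LL^n$ with $\ord(\bar\gamma-\gamma)>\delta$ for all states of the chain.}
For $\nu<L$, the coefficient $a_\nu$ of $t^\nu$ in $\gamma$ is eventually constant along the chain. The set $\mathsf E=\{\nu<L:a_\nu\ne0\}$ is finite below each $\delta<L$. It suffices to prove that $\mathsf E$ is finite, so assume the contrary.

Call a compact subanalytic set $\mathcal X\subset\mathcal N_L$ \textit{close} if $\ord\dist(x,\mathcal X)>\delta$ for all states of the chain. If this fails for one state, then $\ord\dist(x,\mathcal X)$ keeps the same value, smaller than $L$, for all later states. The set $\mathcal N_L$ is close. Choose a close set of least dimension and decompose it into regular cells. For one of the cells, $\overline\Sigma$ is close. Let $\pi(x)$ be a point of $\overline\Sigma(\LL)$ nearest to $x$. We claim that, for some $x_0\in\Sigma(\LL)$ and all sufficiently late states,
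\begin{equation}\label{proj}
\ord\mathsf P(x-x_0)>\delta,
\end{equation}
where $\mathsf P$ is the orthogonal projection onto $(T_{x_0}\Sigma)^\perp$. This is clear if $\Sigma$ is a point. Otherwise $\partial\Sigma$ has smaller dimension and is not close. For late states we then have $\pi(x)\in\Sigma(\LL)$ and $\ord\dist(\pi(x),\partial\Sigma)=L'$, with $L'<L$ fixed. Let $x_0$ be the point $\pi(x)$ for one such state, of level $\delta_0>(L+L')/2$. For later states, \eqref{flat} gives $\ord\mathsf P(\pi(x)-x_0)\ge2\delta_0-L'>L$, and \eqref{proj} follows.

By the definition of $\mathcal N_L$, the form $\ell\cdot dz$ vanishes on $\Sigma$, and hence so does $d\ell\wedge dz$. Let $\mathsf P_0$ be the constant term of $\mathsf P$. Taking constant terms, we see that $\ker\mathsf P_0\subset\R^{2n}$ is isotropic.

For $\nu\in\mathsf E$, let $\mathsf G_\nu\subset\mathbb Q$ be the group generated by the smaller elements of $\mathsf E$ and by the finitely many exponents $\le L$ of $\mathsf P$ and $x_0$. Finitely generated subgroups of $\mathbb Q$ are discrete, while $\mathsf E$ is bounded and infinite. So $\nu\notin\mathsf G_\nu$ for infinitely many $\nu$. For such a $\nu$ and a state of level $\delta>\nu$, \eqref{lin} shows that
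$$
x=(\text{terms with exponents in }\mathsf G_\nu)+(a_\nu,c(\nu)a_\nu)\,t^\nu+o(t^\nu).
$$
The coefficient of $t^\nu$ in \eqref{proj} then gives $(a_\nu,c(\nu)a_\nu)\in\ker\mathsf P_0$. For two such exponents, isotropy yields $(c(\nu)-c(\nu'))\,a_\nu\cdot a_{\nu'}=0$. We have found infinitely many nonzero orthogonal vectors in $\R^n$, which is absurd.

\medskip\noindent\textit{Step 2: if $L$ is finite, the chain can be extended.}
If $L$ is not attained, take $\bar\gamma$ from Step 1 and $\delta'=L$. If it is attained at $(\gamma,\ell)$, take $\bar\gamma=\gamma$ and $\delta'=\min\{L+1,\ord(\Ac[\gamma]-\ell)\}$. By transfer, the function
$$
\mathcal J(y)=\Ac[\bar\gamma]\cdot(y-\bar\gamma)+\frac{c(\delta')}2|y-\bar\gamma|^2
$$
has a minimum point $\gamma'=\bar\gamma+h$ on $Z(\LL)$. Put $\ell'=\nabla\mathcal J(\gamma')=\Ac[\bar\gamma]+c(\delta')h$. Minimality is exactly the inequality defining $\mathcal N_{\delta'}$, at $(\gamma',\ell')$.

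For a state $(\gamma,\ell)$ of the chain, of level $\delta$, combine $\mathcal J(\gamma')\le\mathcal J(\gamma)$ with the inequality defining $\mathcal N_\delta$. This gives
$$
\frac{c(\delta')-c(\delta)}2\,|\gamma'-\gamma|\le|\nabla\mathcal J(\gamma)-\ell|=O\big(|\Ac[\gamma]-\ell|+|\gamma-\bar\gamma|\big).
$$
Hence $\ord(\gamma'-\gamma)>\delta$ for every state, and in both cases $\ord h\ge\delta'$. In particular $\ell'$ is infinitesimal. By \eqref{lin},
$$
\Ac[\gamma']-\ell'=\big(D^2-D-c(\delta')\big)h+O(t|h|)
$$
has order greater than $\delta'$. So $(\gamma',\ell')$ is a state later than the whole chain, contradicting maximality.

\medskip\noindent\textit{Step 3: conclusion.}
Since $L=\infty$, the chain converges to a point $(\hat\gamma,\hat\ell)$ with $\hat\gamma\in Z(\LL)$ and $\hat\ell=\Ac[\hat\gamma]$. Given $y\in Z(\LL)\setminus\{\hat\gamma\}$, a state of level $\delta>2\ord(y-\hat\gamma)$ shows that $\hat\ell\cdot(y-\hat\gamma)\ge-(c(\delta)+1)|y-\hat\gamma|^2$. So the required inequality holds for every infinitely large $\Lambda$, and by overspill for a real one.
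\end{proof}

The series $\hat\gamma$ need not converge. The point of the next lemma is that $C_0$ does not depend on the order of truncation.

\begin{Lemma}\label{track}
There is $C_0$ with the following property. For every integer $N\ge3$, let $\gamma$ be the sum of the terms of $\hat\gamma$ with exponent at most $N$, and let $\ell=\Ac[\gamma]$. There are $s_N>0$ and a locally Lipschitz map $v:(0,s_N]\times\Omega\to\R^n$ such that, with $h=z-\gamma(s)$ and $D=s\frac d{ds}$:
\begin{enumerate}
\item[(i)] $\dist(\gamma(s),Z)\le s^N$, and $\ell\cdot h+C_0|h|^2+s^N\ge0$ for $z\in Z$;
\item[(ii)] for all $z\in\Omega$,
$$
|\nabla U(z)\cdot(D\gamma+v)|\le C_0U(z),\quad|v|\le C_0(|h|+s^N),\quad|D\ell\cdot h+\ell\cdot v|\le C_0(|\ell\cdot h|+s^N);
$$
\item[(iii)] along every Lipschitz curve $z(s)$, $\ |D[v(s,z(s))]|\le C_0(|Dh|+|h|+s^N)$ almost everywhere.
\end{enumerate}
\end{Lemma}

\begin{proof}
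The series $\hat\gamma-\gamma$ and $\hat\ell-\ell$ have order greater than $N$. So (i) follows from Lemma \ref{formal} by transfer.

For $\tau\in[1,2]\subset\LL$, we may substitute $t\tau$ for $t$ in a series, term by term. With $\tau=(3+x)/2$, the resulting functions are of the type allowed for overspill. Take $2^n$ points $(\tau_i,z_i)$ of $[1,2]\times\Omega$ over $\LL$, and set
$$
h_i=z_i-\hat\gamma(t\tau_i),\qquad\kappa_i=1+\frac{D\tau_i}{\tau_i},\qquad v_i=\frac{Dh_i}{\kappa_i}.
$$
Here $\kappa_i-1$ is infinitesimal, $\kappa_i-\kappa_j=O(\tau_i-\tau_j)$, and $D[f(t\tau_i)]=\kappa_i(Df)(t\tau_i)$ for every series $f$. Apply the relation $Dx=O(x)$ to $U(z_i)$, to $h_i$, to $\hat\ell(t\tau_i)\cdot h_i$ and to $h_i-h_j$. With $D\hat\gamma$, $\hat\ell$ and $D\hat\ell$ evaluated at $t\tau_i$, we obtain
\begin{gather*}
|\nabla U(z_i)\cdot(D\hat\gamma+v_i)|\le CU(z_i),\qquad|v_i|\le C|h_i|,\qquad|D\hat\ell\cdot h_i+\hat\ell\cdot v_i|\le C|\hat\ell\cdot h_i|,\\
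|v_i-v_j|\le C\big(|h_i-h_j|+|\tau_ih_i-\tau_jh_j|\big).
\end{gather*}
In the last inequality we used $|h_j||\tau_i-\tau_j|\le|\tau_ih_i-\tau_jh_j|+2|h_i-h_j|$.

The real constant $C$ depends on the configuration. However, the statement ``for every configuration there exist $v_i$ satisfying these inequalities'' is true for every infinitely large $C$. By overspill it is true for one real $C$, which does not involve $N$.

Now replace $\hat\gamma,\hat\ell$ by $\gamma,\ell$, keeping $z_i$ and the sum $D\hat\gamma+v_i$ unchanged. A series $f$ of order greater than $N$ satisfies $f(t\tau)=o(t^N)$ and $|f(t\tau)-f(t\tau')|\le t^N|\tau-\tau'|$, and $t^N\le(t\tau)^N$. So, with a constant independent of $N$, the new $v_i$ satisfy (ii) at $s=t\tau_i$, and they are Lipschitz for the metric
$$
|h-h'|+|\tau h-\tau'h'|+t^N|\tau-\tau'|\qquad\text{on }[1,2]\times\Omega .
$$
The existence of such $v_i$ for all configurations is a first-order statement about $t$ in $\R_{\rm an}$. It therefore holds for all small real $t$.

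The conditions (ii) define compact convex sets of vectors $v$. By Theorem \ref{FS}, there is a selection on $[t,2t]\times\Omega$ which is Lipschitz for the above metric, and this implies (iii). Finally, glue the selections for $t=(2/3)^j$ by a partition of unity $\chi^j(s)$ with $|D\chi^j|\le C$. This preserves (ii) by convexity, and (iii) because of the bound on $|v|$.
\end{proof}

\subsection{Non-strict minimizers - End of the proof of Theorem \ref{main}}

Suppose, for a contradiction, that the non-strict minimizer $\QQ$ is stable. We shall choose $N$ large, and then $s_1\le\min\{s_N,1\}$ small, so that in particular $|\gamma'|+s|\gamma''|+|\ell|\le2$ on $(0,s_1]$. Primes now denote $d/ds$. Constants do not depend on $N$, $s_1$, or on the parameters $s_0,\eps$ below.

Given $0<s_0<s_1$, choose $z_0\in Z$ with $|z_0-\gamma(s_0)|\le s_0^N$. Consider the solution with $\mu=0$ and data
$$
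a=\Phi(z_0),\qquad b=\eps K_{z_0}^{-1}d\Phi(z_0)\gamma'(s_0).
$$
By stability, we can fix $s_0$ so small that, for all small $\eps$, this solution is global, remains in the domain of our coordinates, and satisfies
\begin{equation}\label{trap}
|z|\le s_1/4 .
\end{equation}

\medskip\noindent\textit{Step 1: the limit $\eps\to0$.}
We use the slow time $s=s_0+\eps t\in[s_0,s_1]$. Write $a_\eps,z_\eps,\eta_\eps$ for $a,z,\eta$, and $\beta_\eps=b/\eps$, $p_\eps=p/\eps$. The conserved quantity $\eps^{-2}\HH$ tends to $E_0=\frac12g_{z_0}(\gamma'(s_0),\gamma'(s_0))\le C$. Since $U\ge0$, \eqref{coer} gives $\|\beta_\eps\|\le C$ and $U(z_\eps)+\|\eta_\eps\|^2\le C\eps^2$. Moreover
$$
\EE=[V(a)-U(z)]+\tfrac12(K_zb,b)+O\big(\|b\|^2(\|\eta\|+\|b\|)\big).
$$
This expansion may be differentiated in $z$, and the $z$-derivative of the bracket is $O(\|\eta\|^2)$. Together with \eqref{exact}, we get
\begin{equation}\label{slow}
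a_\eps'=K_{z_\eps}\beta_\eps+O(\eps),\qquad p_\eps'=-\eps^{-2}\nabla U(z_\eps)+\mathcal Q_{z_\eps}(\beta_\eps)+O(\eps^{-2}\|\eta_\eps\|^2)+O(\eps),
\end{equation}
where the quadratic map $\mathcal Q_z$ has components
$$
\mathcal Q_z(\beta)_j=-\tfrac12(\partial_jK_z\beta,\beta)+\sum_k(\beta,\partial_j\partial_k\Phi(z))\,(K_z\beta,\chi_k).
$$

In particular $|z_\eps'|\le C$. Along a subsequence, $z_\eps\to z$ uniformly, with $z(s)\in Z$, and $\beta_\eps\rightharpoonup\beta$ weakly-$*$ in $L^\infty([s_0,s_1];E)$. Also $a_\eps\to\Phi(z)$ uniformly. The first equation in \eqref{slow} gives $K_z\beta=d\Phi(z)z'$, and so $(K_z\beta,\chi_k)=z_k'$. From the definition of $g$,
$$
p_\eps\rightharpoonup g_zz',\qquad(K_z\beta,\beta)=g_z(z',z'),\qquad\mathcal Q_z(\beta)=\tfrac12\nabla_zg_z(z',z').
$$
By conservation of energy,
$$
\Pi_\eps:=\eps^{-2}V(a_\eps)+\tfrac12\big(K_z(\beta_\eps-\beta),\beta_\eps-\beta\big)\ \rightharpoonup\ \Pi:=E_0-\tfrac12g_z(z',z')\ge0 .
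$$
Thus $\Pi$ is the energy lost to oscillations and radiation. We have, uniformly in $s$,
\begin{equation}\label{defect}
\eps^{-2}\big(U(z_\eps)+\|\eta_\eps\|^2\big)+\|\beta_\eps-\beta\|^2+|z_\eps'-z'|^2+|p_\eps-g_zz'|^2\le C\Pi_\eps+o(1).
\end{equation}

\medskip\noindent\textit{Step 2: the momentum along the curve.}
Put
$$
h=z-\gamma,\qquad\Delta=s^2(\Pi+|h'|^2)+|h|^2+s^N,\qquad W_\eps=\gamma'+\frac{v(s,z_\eps)}s,\qquad W=\gamma'+\frac{v(s,z)}s .
$$
Since $|z_\eps|\le Cs$, we have $|W_\eps|\le C$. Also $W_\eps\to W$ uniformly and $W_\eps'\rightharpoonup W'$. By (ii), the singular term in \eqref{slow} satisfies $\eps^{-2}|\nabla U(z_\eps)\cdot W_\eps|\le C\Pi_\eps/s$. Therefore
$$
(p_\eps\cdot W_\eps)'=\mathcal Q_z(\beta_\eps)\cdot W+g_z(z',W_\eps')+(p_\eps-g_zz')\cdot\gamma''+(p_\eps-g_zz')\cdot\Big(\frac{v(s,z_\eps)}s\Big)'+O\Big(\frac{\Pi_\eps}s\Big)+o(1).
$$
The third term tends weakly to zero. By (ii), (iii), \eqref{defect} and Young's inequality, every weak limit of the fourth term is $O(\Delta/s^3)$. Every weak limit of $\mathcal Q_z(\beta_\eps)$ equals $\mathcal Q_z(\beta)+O(\Pi)$. So, along a subsequence, $p_\eps\cdot W_\eps$ converges uniformly to a Lipschitz function $\Xi$. It satisfies $\Xi(s_0)=g_{z_0}(\gamma',W)(s_0)$ and, almost everywhere,
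\begin{equation}\label{mom}
\Xi=g_z(z',W),\qquad\Xi'=g_z(z',W')+\tfrac12(\partial_Wg_z)(z',z')+O(\Delta/s^3).
\end{equation}

\medskip\noindent\textit{Step 3: a relative energy.}
Let $y=z'-W=h'-v/s$, so that $s^2|y|^2\le C\Delta$. The Lipschitz function
$$
\Theta_0=E_0-\Xi+\tfrac12g_z(W,W)
$$
equals $\Pi+\frac12g_z(y,y)$ almost everywhere, and $\Theta_0(s_0)=\frac12s_0^{-2}g_{z_0}(v,v)$. Substituting $z'=W+y$ in \eqref{mom},
$$
\Theta_0'=-y\cdot\big(g_zW'+\mathsf C_z(W)\big)+O(\Delta/s^3).
$$
By (ii) and (iii), $g_zW'+\mathsf C_z(W)=s^{-2}\ell+O(s^{-2}\Delta^{1/2})$. Using also the last inequality in (ii), we find
$$
s^2\Theta_0'=-\ell\cdot y+O\Big(\frac\Delta s\Big),\qquad(\ell\cdot h)'=\ell\cdot y+\frac{D\ell\cdot h+\ell\cdot v}s=\ell\cdot y+O\Big(\frac{|\ell\cdot h|+s^N}s\Big).
$$
The terms $\ell\cdot y$ cancel in the derivative of
$$
\Theta=s^2\Theta_0+\ell\cdot h+(C_0+1)|h|^2 .
$$
Since $z(s)\in Z$, (i) and (ii) give $\Delta+|\ell\cdot h|\le C(\Theta+2s^N)$. Hence
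$$
s\Theta'\le C_1(\Theta+2s^N),\qquad\Theta(s_0)\le Cs_0^N,
$$
with $C_1$ independent of $N$.

Choose $N\ge\max\{3,C_1+1\}$. Integrating $(s^{-C_1}\Theta)'\le2C_1s^{N-C_1-1}$, we get $\Theta\le Cs^N$, and so $|h|^2\le Cs^N$ on $[s_0,s_1]$. Since $|\gamma(s)|=s+o(s)$, this yields $|z(s_1)|\ge s_1/2$ if $s_1$ was chosen small. This contradicts \eqref{trap}. Together with Lemma \ref{stab} and Section \ref{sec:non}, it proves Theorem \ref{main}.\hfill\qed

\section{Applications}

\subsection{Positive bound-states and critical nonlinearities}

\begin{proof}[Proof of Proposition \ref{pos}]
By the growth bound in Assumption \ref{a1}, $H$ is a continuous polynomial on $X$, and it is invariant under conjugation. By elliptic regularity, $\QQ$ is smooth. So every real $b\in C_c^\infty$ has the form $\phi\QQ$ with $\phi\in C_c^\infty(\R^d;\R^m)$. Since $S'(\QQ)=0$,
$$
\langle L_-b,b\rangle=\frac{d^2}{d\tau^2}S(e^{i\tau\phi}\QQ)\Big|_{\tau=0}=\sum_j\int Q_j^2|\nabla\phi_j|^2+\sum_kc_k\int\QQ^{\alpha_k+\beta_k}\big((\alpha_k-\beta_k)\cdot\phi\big)^2 .
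$$
By density and Fatou's lemma, the left-hand side dominates the right-hand side for every real $b\in X$. Hence $L_-\ge0$, and $b\in\ker L_-$ forces $\phi$ to be a constant in $\fg$. The reverse inclusion follows from gauge invariance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crit}]
The path $\QQ^\lambda=\lambda^{d/2}\QQ(\lambda\,\cdot)$ is continuous in $X$ and preserves the masses. For $\lambda\neq1$ it is not in $\OO$, since $\|\nabla\QQ^\lambda\|_{L^2}=\lambda\|\nabla\QQ\|_{L^2}$. Along it, $H$ is an affine function of $\lambda^2$. So $\QQ$ is not a strict local minimizer, and Theorem \ref{main} applies.
\end{proof}

\subsection{Cubic Schr\"odinger system}

\begin{proof}[Proof of Proposition \ref{nonclosed}]
The quadratic part of $S$ is $\frac12\|\uu\|_{H^1}^2$. We have $|u_1|^4+2\kappa|u_1u_2|^2+|u_2|^4\le\frac{1+\kappa}2|\uu|^4$ and $\||\uu|\|_{H^1}\le\|\uu\|_{H^1}$, with equalities at $\QQ$. Since $q$ is an optimizer for the embedding $H^1(\R)\subset L^4(\R)$, $\QQ$ minimizes $S$ on a level set of the quartic term. So it is minimal.

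On functions $(f,f)$ and $(f,-f)$, the operator $L_+$ acts respectively as
$$
L_1=-\partial_x^2+1-3q^2,\qquad L_2=-\partial_x^2+1-\frac{3-\kappa}{1+\kappa}\,q^2\ \ge\ -\partial_x^2+1-q^2 .
$$
By \cite{We}, $L_1$ is coercive on $\{q,q'\}^\perp$ and $-\partial_x^2+1-q^2$ is coercive on $\{q\}^\perp$. For the two-dimensional gauge torus, Proposition \ref{pos} applies, and $n=0$ in Section \ref{sec:pot}. Hence $\QQ$ is stable modulo this torus and translations.

If $\nu$ is irrational, this torus is $\TT$, so $\QQ$ is orbitally stable. On the other hand, $\Psi=(\nu q,-q)$ is a mass transfer with $dM_\omega(\QQ)\Psi=0$, and
$$
\langle S''(\QQ)\Psi,\Psi\rangle=\frac{(\nu-1)^2}2\langle L_1q,q\rangle+\frac{(\nu+1)^2}2\langle L_2q,q\rangle=\Big(\frac{\kappa-1}{\kappa+1}(\nu+1)^2-(\nu-1)^2\Big)\int q^4 .
$$
This is negative under the hypothesis of the first assertion.

If $\nu=\kappa=1$, the system is invariant under $U(2)$, and $\int u_1\bar u_2$ is conserved. For a solution starting near $\QQ$, this keeps the difference of the two phases small. So $\QQ$ is stable modulo the diagonal circle $\TT$ and translations. However, the functions $\sqrt2\,(q\cos\alpha,q\sin\alpha)$ all have the same energy and the same mass $M_\omega$ as $\QQ$.
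\end{proof}

\appendix
\section{Total instability in classical mechanics}

The following statement was announced by Palamodov \cite{Pa1}. A proof was proposed in the preprint \cite{Bu}, but the later paper \cite{BP} still lists it as a conjecture. The main theorems of \cite{Yu,BJK} provide particular escaping motions, whereas this one concerns all motions of negative energy.

\begin{Prop}
Let $U$ be real analytic near $0\in\R^n$, with $U(0)=0$, and let $g$ be a $C^2$ Riemannian metric. There are $\rho,C>0$ such that no motion of the Lagrangian $\frac12g_z(\dot z,\dot z)-U(z)$ with energy $\HH<0$ stays in $\{|z|\le\rho\}$ for a time longer than $C/|\HH|$.
\end{Prop}

\begin{proof}
After a linear change of variables, $g_0=\mathrm{Id}$. With $p=g_z\dot z$ and $\EE=\frac12g_z(\dot z,\dot z)$, the relations \eqref{newton} hold with $|z|$ in place of $\|w\|$. The computation of Section \ref{sec:non} then applies unchanged.
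\end{proof}

\end{document}
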